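\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand\reg{\operatorname{reg}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\cO{\mathcal O}
\newcommand\cI{\mathcal I}
\newcommand\cE{\mathcal E}
\newcommand\cM{\mathcal M}
\newcommand\cQ{\mathcal Q}
\newcommand\cP{\mathcal P}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\Lotimes{\otimes^{\mathbf L}}

\begin{document}

\title[Regularity, degree and the canonical class]
{On regularity, degree, and the canonical class of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

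\begin{abstract}
Let $X\subset\PP^{n+e}$ be a smooth complex variety of dimension $n$ and degree $d$. The Eisenbud--Goto conjecture, which is open for smooth varieties, predicts that $\reg(X)\le d-e+1$. We show that $\reg(X)$ exceeds $d$ by at most an explicit intersection number of the canonical class. If $X$ has Picard number one, and in particular if $n\ge e+2$, we prove that $\reg(X)\le 2d$. If $n\ge e+5(\log_2e)^2$, we prove the conjectured bound up to a factor which tends to $1$ as $e\to\infty$, uniformly in the dimension and the degree. The proofs use a complex on the Galois closure of a linear projection, which reduces regularity to positivity of the conormal bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper $X\subset\PP^{n+e}$ is a smooth, irreducible, non-degenerate complex variety of dimension $n\ge1$, codimension $e\ge 1$ and degree $d$. Its hyperplane class is $H$ and its ideal sheaf is $\cI_X$.

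Syzygies of low degree restrict the way in which a variety can meet linear spaces. This was made precise by Eisenbud, Green, Hulek and Popescu \cite{EGHP} and, for cubic equations, by Ahn and Kwak \cite{AK}, who treat a finite linear section as a fiber of a projection and bound its length by Betti numbers. The opposite direction is harder: one would like to bound the degrees of all syzygies, that is, the regularity, by the length $d$ of a fiber. Eisenbud and Goto \cite{EG} conjectured that
\begin{equation}\label{eq:EG}
\reg(X)\le d-e+1 .
\end{equation}
For singular varieties McCullough and Peeva \cite{MP} showed that no polynomial in $d$ is an upper bound. For smooth varieties the main published results can be summarized as follows.

\begin{thm}\label{known}
Let $X\subset \PP^{n+e}$ be as above.
\begin{itemize}
\item[(a)] The inequality \eqref{eq:EG} holds if $n\le2$ {\rm(\cite{GLP,L1})}.
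\item[(b)] The sheaf $\cO_X$ is $(d-e)$-regular {\rm(\cite{No,KP})}.
\item[(c)] One has $\reg(X)\le\min\{e,n+1\}(d-1)+1$ {\rm(\cite{BEL}; see also Mumford's bound in \cite{BM})}.
\end{itemize}
\end{thm}

In small dimensions, generic projections give \eqref{eq:EG} up to an additive constant (see \cite{K}). In (c), however, the coefficient of $d$ is unbounded. We ask how much of this growth can be removed. Put
\[
\Delta=K_X+(n+1)H,\qquad
\nu(X)=\sup_{V}\ \dim V\cdot\frac{\Delta\cdot H^{\dim V-1}\cdot V}{\deg V},
\]
where $V$ runs over the irreducible subvarieties of $X$ of positive dimension, including $X$. The class $\Delta$ is the ramification class of a finite linear projection $X\to\PP^n$. It is nef, and $0\le\nu(X)\le n\rho$ whenever $\rho H-\Delta$ is nef. We prove the following.

\begin{thm}\label{main}
Let $X\subset\PP^{n+e}$ be a smooth non-degenerate variety of dimension $n$ and degree $d$.
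\begin{itemize}
\item[(a)] One always has $\reg(X)\le d+\lfloor\nu(X)\rfloor$.
\item[(b)] If $K_X$ is numerically proportional to $H$, then
\[
\reg(X)\le 2d .
\]
This applies to every $X$ of Picard number one, and so to every $X$ with $n\ge e+2$.
\item[(c)] Let $c$ be an integer with $2\le c\le e$ and $n\ge e+c^2-1$. Then $d\ge 2^c$ and
\[
\reg(X)\le\Bigl(1+\frac{2ec}{2^c-1}\Bigr)d .
\]
\end{itemize}
\end{thm}

\begin{corollary}\label{asymptotic}
If $e\ge16$ and $n\ge e+5(\log_2e)^2$, then
\[
\reg(X)\le\Bigl(1+O\Bigl(\frac{\log e}{e}\Bigr)\Bigr)(d-e+1),
\]
with an absolute implied constant.
\end{corollary}

No hypothesis on the degree is made. These results fall short of \eqref{eq:EG} itself, since our method never gives a bound below $d$. Moreover, for $X$ of larger Picard number we do not bound $\nu(X)$ by an absolute multiple of $d$.

The proof starts, as in \cite{L1,AK}, from a linear projection. On the Galois closure of $X\to\PP^n$, the variety $X$ breaks into $d$ sections of a projective bundle, each cut out by equations of degree one. The tensor product of their resolutions behaves like a $d$-regular ideal, and it has a trace map to $\cI_X$. This is a relative form of the products of linear ideals studied by Conca--Herzog \cite{CH} and Derksen--Sidman \cite{DS}. The complex has complicated homology where sections collide. We never compute that homology. Instead we tensor the complex with $\cI_X$, after which all error terms are exterior powers of the conormal bundle. These are treated in (a) by Skoda's curvature estimate \cite{S} and Chen's solution of the $J$-equation \cite{C}, and in (b) and (c) by Kawamata--Viehweg vanishing and Castelnuovo theory.

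\section{Preliminaries}

\subsection{Notations and Definitions}
\begin{itemize}
\item We put $r=n+e$. The variety $X$ is \emph{$m$-regular} if $H^i(\cI_X(m-i))=0$ for all $i>0$, and $\reg(X)$ is the least such $m$. In the language of \cite{EGHP,AK}, an $m$-regular variety satisfies $\mathbf N_{m,p}$ for every $p$.
\item $N$ is the normal bundle of $X$, and $\cM=N^*(1)$. There is an exact sequence of vector bundles
\begin{equation}\label{eq:conormal}
0\longrightarrow\cM\longrightarrow\cO_X^{\,r+1}\longrightarrow\cQ\longrightarrow0,
\end{equation}
where $\cQ$ is the bundle of first jets of $\cO_X(1)$. Both $\cQ$ and $\cM^*=N(-1)$ are globally generated with determinant $\cO_X(\Delta)$.
\item On a variety mapping to $\PP^r$, the symbols $H$ and $\cO(1)$ denote pullbacks. For a complex, $H^i$ means hypercohomology.
\item If $n\ge e+2$, then $\operatorname{Pic}X=\mathbb Z H$, by the Barth--Larsen theorem \cite{La}.
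\end{itemize}

We need the vanishing theorems of Griffiths and Demailly \cite{D} with a nef and big twist.

\begin{lemma}\label{vanishing}
Let $T$ be a smooth projective variety, $\cE$ a globally generated vector bundle and $A$ a nef and big line bundle on $T$. For $q>0$ and $j\ge0$,
\[
H^q(\omega_T\otimes\Sym^j\cE\otimes\det\cE\otimes A)=0,\qquad
H^q(\omega_T\otimes\wedge^j\cE\otimes(\det\cE)^{j}\otimes A)=0 .
\]
\end{lemma}

\begin{proof}
Let $s$ be the rank of $\cE$. The first group is $H^q(\omega_G\otimes\cO_G(s+j)\otimes A)$ for $G=\PP(\cE)$. For $j\le s$, the second is $H^q(\omega_G\otimes\cO_G(s+1)\otimes A)$, where $G$ is the Grassmann bundle of rank $j$ quotients of $\cE$; indeed $\omega_{G/T}=\cO_G(-s)\otimes(\det\cE)^j$. In both cases $\cO_G(1)$ is nef and relatively ample. So $\omega_G$ is twisted by a nef and big line bundle, and Kawamata--Viehweg vanishing applies.
\end{proof}

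\subsection{The Product Complex of a Projection}\label{construction}
Choose coordinates $y_0,\dots,y_n,z_1,\dots,z_e$ such that $\Lambda=\{y_0=\dots=y_n=0\}$ is disjoint from $X$. Projection from $\Lambda$ is a finite map $\pi:X\to\PP^n$ of degree $d$. Let $T$ be a projective resolution of the normalization of $\PP^n$ in a Galois closure of $\CC(X)/\CC(\PP^n)$. There are generically finite morphisms
\[
p_1,\dots,p_d:T\longrightarrow X
\]
over $\PP^n$. Over a dense open set $U\subset\PP^n$, the map $T\to\PP^n$ is finite and \'etale, and the values of $p_1,\dots,p_d$ at a point of $T$ are the $d$ points of the corresponding fiber of $\pi$.

The blow-up of $\PP^r$ along $\Lambda$ is the bundle $\PP(\cO(1)\oplus\cO^e)$ over $\PP^n$. Let $W$ be its pullback to $T$. Then $W$ is smooth of dimension $r$, and the natural map $\varphi:W\to\PP^r$ is generically finite. Put $\omega_\varphi=\omega_W(r+1)$. Each $p_t$ defines a section $\sigma_t:T\to W$ with $\varphi\sigma_t=p_t$, and the canonical bundle formula for $W\to T$ gives
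\begin{equation}\label{eq:adjunction}
\sigma_t^*\omega_\varphi=\omega_T(n+1).
\end{equation}

Let $u$ be the equation of the pullback of the exceptional divisor. The subvariety $\sigma_t(T)$ is the zero scheme of the $e$ sections $z_i-u\cdot p_t^*z_i$ of $\cO_W(1)$. Its ideal therefore has a Koszul resolution $\mathcal K_t$, whose term in homological degree $j$ is a sum of copies of $\cO_W(-1-j)$. Define
\[
\cP_0=\cO_W,\qquad \cP_t=\mathcal K_1\otimes\dots\otimes\mathcal K_t,\qquad
\cA_t=\mathbf R\varphi_*(\omega_\varphi\otimes\cP_t).
\]
The term of $\cP_t$ in homological degree $j$ is a sum of copies of $\cO_W(-t-j)$. By Grauert--Riemenschneider vanishing and the projection formula, $\cA_t$ has no cohomology sheaves in positive degree, and $\cA_0=\varphi_*\omega_\varphi$.

The cone of $\mathcal K_t\to\cO_W$ is $\sigma_{t*}\cO_T$. Using \eqref{eq:adjunction}, we obtain exact triangles on $\PP^r$
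\begin{equation}\label{eq:triangle}
\cA_t\longrightarrow\cA_{t-1}\longrightarrow\cB_t,\qquad
\cB_t=\mathbf Rp_{t*}\bigl(\omega_T(n+1)\otimes\sigma_t^*\cP_{t-1}\bigr).
\end{equation}
The trace $\cA_0\to\cO_{\PP^r}$ is a split surjection, because its composition with the Jacobian section $\cO_{\PP^r}\to\cA_0$ is multiplication by $\deg\varphi$. Write $\varepsilon:\cA_d\to\cO_{\PP^r}$ for the composite of $\cA_d\to\cA_0$ with the trace.

\begin{lemma}\label{product}
With this notation:
\begin{itemize}
\item[(a)] $H^1(\cA_d(k))=0$ for $k\ge d-1$.
\item[(b)] The map $1\otimes\varepsilon:\cI_X\Lotimes\cA_d\to\cI_X$ factors through $\cA_d$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) It suffices that $H^{1+j}(W,\omega_W(k+r+1-d-j))=0$ for $0\le j\le r-1$. The twist is at least $k+2-d\ge1$, and $H$ is nef and big on $W$. So this is Kawamata--Viehweg vanishing.

(b) A morphism from a complex with no cohomology in positive degree to a sheaf is determined by the map it induces on $\mathcal H^0$. We use this twice.

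First consider $\cA_d\to\cO_{\PP^r}\to\cO_X$. Over the open subset of $\PP^r\setminus\Lambda$ lying above $U$, the map $\varphi$ is finite and \'etale, the preimage of $X$ is the union of the sections $\sigma_t$, and the trace is summation over fibers. The image of $\cP_d\to\cO_W$ vanishes on all these sections. Hence $\mathcal H^0(\cA_d)\to\cO_X$ vanishes at the generic point of $X$, and so it is zero. Consequently $\varepsilon$ lifts to a morphism $\varepsilon':\cA_d\to\cI_X$.

Now compare $1\otimes\varepsilon$ with the composite
\[
\cI_X\Lotimes\cA_d\longrightarrow\cO_{\PP^r}\Lotimes\cA_d=\cA_d\xrightarrow{\ \varepsilon'\ }\cI_X .
\]
On $\mathcal H^0=\cI_X\otimes\mathcal H^0(\cA_d)$, both send $f\otimes a$ to $f\varepsilon(a)$. So they are equal.
\end{proof}

All three parts of Theorem~\ref{main} rest on the following criterion.

\begin{proposition}\label{criterion}
Let $w\ge0$ be an integer such that $(w+1)H-\Delta$ is ample. Suppose that, for every surjective generically finite morphism $p:T\to X$ from a smooth projective variety,
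\begin{equation}\label{eq:hyp}
H^q\bigl(T,\omega_T\otimes p^*(\wedge^a\cM)(\ell)\bigr)=0
\qquad\text{for } 1\le a\le q\le n \text{ and }\ell\ge w+n+1-q .
\end{equation}
Then $\reg(X)\le d+w$.
\end{proposition}

\begin{proof}
Put $k=d+w-1$. By the projection formula,
\[
H^1(\cI_X\Lotimes\cB_t(k))=H^1\bigl(T,\ \omega_T(k+n+1)\otimes\mathbf Lp_t^*\cI_X\otimes\sigma_t^*\cP_{t-1}\bigr),
\]
where $p_t$ is viewed as a map to $\PP^r$. Since $X$ is smooth, $\mathcal Tor_{a-1}(\cI_X,\cO_X)=\wedge^aN^*$ for $a\ge 1$. These sheaves are locally free on $X$. Hence the homology of $\mathbf Lp_t^*\cI_X$ in degree $a-1$ is $p_t^*(\wedge^a\cM)(-a)$.

Filter $\mathbf Lp_t^*\cI_X$ by its homology sheaves and $\sigma_t^*\cP_{t-1}$ by its terms. The homology in degree $a-1$ and the term in degree $j$ contribute copies of
\[
H^{q}\bigl(T,\omega_T\otimes p_t^*(\wedge^a\cM)(\ell)\bigr),\qquad q=a+j,\quad \ell=k+n+2-t-q .
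\]
As $t\le d$, we have $\ell\ge w+n+1-q$. These groups vanish by \eqref{eq:hyp} if $q\le n$, and trivially if $q>n$. Thus $H^1(\cI_X\Lotimes\cB_t(k))=0$ for $1\le t\le d$.

By \eqref{eq:triangle} and the splitting of the trace, every map in the chain
\[
H^1(\cI_X\Lotimes\cA_d(k))\to H^1(\cI_X\Lotimes\cA_{d-1}(k))\to\dots\to H^1(\cI_X\Lotimes\cA_0(k))\to H^1(\cI_X(k))
\]
is surjective. By Lemma~\ref{product}, the composite factors through $H^1(\cA_d(k))=0$. Therefore $H^1(\cI_X(d+w-1))=0$.

For $2\le i\le n+1$, the class
\[
(d+w-i)H-K_X=(d+w+n+1-i)H-\Delta
\]
is ample. Kodaira vanishing gives $H^{i-1}(\cO_X(d+w-i))=0$, and this also holds for $i>n+1$. Since $H^i(\cO_{\PP^r}(d+w-i))=0$, we get $H^i(\cI_X(d+w-i))=0$ for all $i\ge2$.
\end{proof}

\section{Regularity of smooth projective varieties}

\subsection{The proof of Theorem~\ref{main} (a)}
We use the following case of Chen's existence theorem for the twisted $J$-equation. A version without the uniform constant $\delta$ is due to Datar and Pingali \cite{DP}.

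\begin{thm}[\cite{C}]\label{chen}
Let $\chi$ be a K\"ahler form and $\alpha$ a K\"ahler class on $X$. Suppose that there is $\delta>0$ such that
\[
\int_V\bigl((1-\delta)\alpha^m-m\,\chi\wedge\alpha^{m-1}\bigr)\ge0
\]
for every subvariety $V$ of dimension $m$, where $1\le m\le n$. Then $\alpha$ contains a K\"ahler form $\Omega$ with $\tr_\Omega\chi+f\chi^n/\Omega^n=1$ for a constant $f>0$. In particular, $\tr_\Omega\chi<1$ everywhere.
\end{thm}

\begin{lemma}\label{nakano}
If $\ell$ is an integer with $\ell>\nu(X)$, then $(\wedge^a\cM)(\ell)$ is Nakano positive for $1\le a\le e$.
\end{lemma}

\begin{proof}
Give the bundles in \eqref{eq:conormal} the metrics induced by the flat metric. Let $\beta$ be the second fundamental form of $\cM$, a $(1,0)$-form with values in $\operatorname{Hom}(\cM,\cQ)$. The semipositive form $\theta=\frac{i}{2\pi}\tr(\beta\wedge\beta^*)$ represents $c_1(\cQ)=\Delta$.

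Choose $\eta>0$ with $\nu(X)+n\eta<\ell$. Put $\chi=\theta+\eta\,\omega_{\rm FS}$ and $\alpha=\ell H$. For $V$ of dimension $m$,
\[
m\int_V\chi\wedge\alpha^{m-1}\le\frac{\nu(X)+n\eta}{\ell}\int_V\alpha^m .
\]
By Theorem~\ref{chen}, the bundle $\cO_X(\ell)$ has a metric whose curvature form $\Omega$ is K\"ahler and satisfies $\tr_\Omega\theta<1$.

At a given point, choose coordinates with $\Omega=\frac{i}{2\pi}\sum dx_j\wedge d\bar x_j$, and write $\beta=\sum\beta_j\,dx_j$. Then $\tr_\Omega\theta=\sum\|\beta_j\|^2$ in the Hilbert--Schmidt norm. The second fundamental form of $\wedge^a\cM\subset\wedge^a\cO_X^{\,r+1}$ has components $\beta_j^{(a)}$, obtained by extending $\beta_j$ as a derivation. In an orthonormal basis diagonalizing $\beta_j^*\beta_j$, one sees that each squared singular value of $\beta_j^{(a)}$ is a sum of $a$ of the squared singular values of $\beta_j$. So the operator norm of $\beta_j^{(a)}$ is at most $\|\beta_j\|$.

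The Nakano form of $(\wedge^a\cM)(\ell)$ on a tensor $\sum\partial_j\otimes v_j$ is
\[
\sum_j|v_j|^2-\Bigl|\sum_j\beta_j^{(a)}v_j\Bigr|^2\ \ge\ (1-\tr_\Omega\theta)\sum_j|v_j|^2 ,
\]
by the Cauchy--Schwarz inequality. It is therefore positive definite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} {\rm (a)}]
Put $w=\lfloor\nu(X)\rfloor$. Taking $V$ to be a curve in the definition of $\nu(X)$ shows that $\nu(X)H-\Delta$ is nef. Hence $(w+1)H-\Delta$ is ample.

In \eqref{eq:hyp} we have $\ell\ge w+1>\nu(X)$. By Lemma~\ref{nakano}, the bundle $p^*(\wedge^a\cM)(\ell)$ is Nakano semipositive on $T$, and it is Nakano positive on the dense open set where $p$ is \'etale. The Bochner--Kodaira--Nakano identity shows that a harmonic $(n,q)$-form with values in this bundle, $q\ge1$, vanishes on that open set, and hence everywhere. This proves \eqref{eq:hyp}, and Proposition~\ref{criterion} applies.
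\end{proof}

\begin{corollary}
If $-K_X$ is nef, then $\reg(X)\le d+n(n+1)$ in every projective embedding of $X$, linearly normal or not.
\end{corollary}

\begin{proof}
The class $(n+1)H-\Delta=-K_X$ is nef, so $\nu(X)\le n(n+1)$.
\end{proof}

\begin{example}
Let $X$ be a smooth curve of type $(1,d-1)$ on a smooth quadric in $\PP^3$, with $d\ge 3$. It has $(d-1)$-secant lines, and $\reg(X)=d-1$. Here $\nu(X)=2-2/d$, so Theorem~\ref{main} (a) gives $\reg(X)\le d+1$. Thus the coefficient of $d$ in (a) cannot be lowered.
\end{example}

\subsection{The proof of Theorem~\ref{main} (b)}
If $\Delta\equiv\rho H$, then $\nu(X)=n\rho$. In small codimension the factor $n$ can be replaced by $e$.

\begin{proposition}\label{nefbound}
Let $\rho\ge1$ be a real number such that $\rho H-\Delta$ is nef. Then
\[
\reg(X)\le d+\max\{\lfloor\rho\rfloor,\ \lfloor e\rho\rfloor-n+1\}\le d+e\rho .
\]
\end{proposition}

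\begin{proof}
Let $w$ be the maximum in the statement. Then $(w+1)H-\Delta$ is ample. We verify \eqref{eq:hyp}, where we may assume that $a\le e$.

Suppose first that $q>a$. From \eqref{eq:conormal} we get the exact sequence
\[
0\to\wedge^a\cM\to\wedge^a\CC^{r+1}\otimes\cO_X\to\wedge^{a-1}\CC^{r+1}\otimes\cQ\to\dots\to\Sym^a\cQ\to0 .
\]
Since $\ell\ge w+1>\rho$, the class $p^*(\ell H-\Delta)$ is nef and big. By Lemma~\ref{vanishing}, the bundles $\omega_T\otimes p^*(\Sym^j\cQ)(\ell)$ have no higher cohomology. Hence $\omega_T\otimes p^*(\wedge^a\cM)(\ell)$ has no cohomology above degree $a$.

Suppose next that $q=a$. With $\cE=\cM^*$ we have
\[
(\wedge^a\cM)(\ell)=\wedge^{e-a}\cE\otimes(\det\cE)^{e-a}\otimes\cO_X\bigl(\ell H-(e-a+1)\Delta\bigr).
\]
Using $\rho\ge1$,
\[
\ell\ge w+n+1-a>e\rho-(a-1)\ge(e-a+1)\rho .
\]
So the last factor is ample on $X$, and its pullback to $T$ is nef and big. Lemma~\ref{vanishing} again gives \eqref{eq:hyp}.
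\end{proof}

The factor $e$ in this bound is offset by Castelnuovo's inequality, which makes $\rho$ at most about $d/e$.

\begin{lemma}\label{castelnuovo}
Suppose that $\Delta\equiv\rho H$ and $e\le n+1$. Then $\rho\ge1$ and $e\rho<d+e-1$.
\end{lemma}

\begin{proof}
Let $C\subset\PP^{e+1}$ be a general curve section of $X$, of genus $g$. By adjunction $2g-2=(\rho-2)d$. Since $d\ge2$, this gives $\rho\ge1$. Write $d-1=te+s$ with $0\le s<e$. Castelnuovo's bound $2g\le t(t-1)e+2ts$ (see \cite{H}) is equivalent to
\begin{equation}\label{eq:cast}
e\rho\le d+e-2+\frac{(s-1)(e-s-1)}{d}.
\end{equation}
Suppose that $e\rho\ge d+e-1=(t+1)e+s$. Then the last term in \eqref{eq:cast} is at least $1$, so $2\le s\le e-2$.

If $\rho$ is an integer, it follows that $\rho\ge t+2$, that is, $e\rho\ge d+e-2+(e-s+1)$. This contradicts \eqref{eq:cast}, because $s-1<d$.

Otherwise $\rho$ is a rational number with reduced denominator $b\ge2$. Some integral combination of $\Delta$ and $H$ is then numerically equal to $H/b$. Hence $d\ge b^n\ge2^n$, and the last term in \eqref{eq:cast} is at most $(e-2)^2/4d\le(n-1)^2/2^{n+2}<1$. This is again a contradiction.
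\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} {\rm (b)}]
If $e>n+1$, a general projection maps $X$ isomorphically onto a non-degenerate variety $X'\subset\PP^{2n+1}$ of degree $d$. The twists of $\cO_X$ and $\cO_{X'}$ have the same cohomology, and $H^1(\cI_X(k))$ is a quotient of $H^1(\cI_{X'}(k))$. Thus $\reg(X)\le\reg(X')$, and we may assume that $e\le n+1$.

By Lemma~\ref{castelnuovo}, we have $\rho<d$ and $\lfloor e\rho\rfloor-n+1\le d+e-n-1\le d$. Proposition~\ref{nefbound} gives $\reg(X)\le 2d$.
\end{proof}

\subsection{The proof of Theorem~\ref{main} (c)}
When $n-e$ is large, we show that a projection to $\PP^n$ has a fiber with a large tangent space. This forces the Hilbert function of a general finite linear section to grow quickly, and so improves Lemma~\ref{castelnuovo}. The first step combines Lazarsfeld's argument for maps of constant rank \cite[\S7.2]{L2} with Zak's theorem on tangencies \cite{Z}. The latter says that a hyperplane is tangent to $X$ along a set of dimension at most $e-1$.

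\begin{lemma}\label{corank}
Suppose that $c\le e$ and $n\ge e+c^2-1$. Then some fiber of $\pi:X\to\PP^n$ has a Zariski tangent space of dimension at least $c$.
\end{lemma}

\begin{proof}
The center $\Lambda$ defines a map $\psi:\cO_X^{\,e}\to N(-1)$ between bundles of rank $e$. Its kernel at $x$ is isomorphic to the tangent space at $x$ of the fiber of $\pi$. Let $\gamma$ be the largest corank of $\psi$. We may assume that $\gamma<e$. Let $\Sigma$ be a reduced irreducible component of the locus where the corank is $\gamma$. It is projective of dimension $m\ge n-\gamma^2$, and $\psi$ has constant rank on it. Consider
\[
Y=\{(x,v,\xi)\in\Sigma\times\Lambda\times(\PP^r)^\vee\ :\ \xi\text{ is tangent to $X$ at $x$, and }v\notin\xi\}.
\]
This variety has dimension $m+2e-2$.

Sending $(x,v,\xi)$ to the line spanned by $\psi_x(v)$ makes $Y$ a fiber bundle over the bundle of lines in the image of $\psi|_\Sigma$. Its fibers are affine spaces, and its base is a projective variety of dimension $m+e-\gamma-1$. Hence
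\[
H^{2(m+e-\gamma-1)}(Y,\mathbb Q)\ne0 .
\]

On the other hand, the projection $f$ from $Y$ to the affine variety $\{(v,\xi):v\notin\xi\}$ is proper. By Zak's theorem its fibers have dimension at most $e-1$. So $R^jf_*\mathbb Q$ vanishes for $j>2(e-1)$, and its support has dimension at most $\dim Y-j/2$. Artin's vanishing theorem and the Leray spectral sequence give $H^i(Y,\mathbb Q)=0$ for $i>\dim Y+e-1$.

Comparing the two statements, we find $m\le2\gamma+e-1$. Therefore $(\gamma+1)^2\ge n-e+2>c^2$, and $\gamma\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} {\rm (c)}]
Let $\Gamma$ be the intersection of $X$ with a general $e$-plane, and let $h_\Gamma$ be its Hilbert function.

\smallskip
\noindent Step {\it I}. We show that $h_\Gamma(c)\ge2^c$; in particular $d\ge2^c$.

Let $Z$ be a fiber given by Lemma~\ref{corank}, with a tangent space of dimension $\gamma\ge c$ at $x$. Since $Z$ is cut out on the smooth $n$-fold $X$ by $n$ equations,
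\[
\cO_{Z,x}\cong\CC[[t_1,\dots,t_\gamma]]/(f_1,\dots,f_\gamma),\qquad f_i\in\mathfrak m^2 .
\]
For general $\lambda\in\CC$, the quadratic parts of the series $f_i+\lambda t_i^2$ form a regular sequence. These series and $\mathfrak m^{c+1}$ then generate an ideal of colength $\sum_{i\le c}\binom{\gamma}{i}\ge2^c$. By upper semicontinuity, $\cO_{Z,x}/\mathfrak m^{c+1}$ has length at least $2^c$. Forms of degree $c$ surject onto this ring, so $h_Z(c)\ge2^c$.

The finite sections of $X$ by $e$-planes form a flat family which contains $Z$. The Hilbert function is lower semicontinuous in this family, and hence $h_\Gamma(c)\ge h_Z(c)$.

\smallskip
\noindent Step {\it II}. We have $n\ge e+3$, so $\cO_X(\Delta)=\cO_X(\rho)$ for an integer $\rho$, and $\rho\ge 1$ by Lemma~\ref{castelnuovo}. We show that $h_\Gamma(\rho-1)<d$.

Write $\Gamma$ as a hyperplane section of a general curve section $C$. Then $\omega_C=\cO_C(\rho-2)$, and there is an exact sequence
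\[
H^0(\cO_C(\rho-1))\longrightarrow H^0(\cO_\Gamma(\rho-1))\longrightarrow H^1(\omega_C)\longrightarrow H^1(\omega_C(1))=0 .
\]
Since $H^1(\omega_C)\neq0$, the first map is not surjective.

\smallskip
\noindent Step {\it III}. The points $\Gamma$ are in uniform position, so by \cite[Chapter~3]{H}
\[
h_\Gamma(i+j)\ge\min\{d,\ h_\Gamma(i)+h_\Gamma(j)-1\}.
\]
Put $t=\lfloor(\rho-1)/c\rfloor$. Steps {\it I} and {\it II} give $t(2^c-1)<d$. As $2^c-1<d$ as well,
\[
\rho\le c(t+1)\le\frac{2cd}{2^c-1}.
\]
Now apply the bound $\reg(X)\le d+e\rho$ of Proposition~\ref{nefbound}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{asymptotic}]
Take $c=\lceil2\log_2e\rceil$. For $e\ge16$ we have $c\le e$ and $c^2-1\le5(\log_2e)^2$, so Theorem~\ref{main} (c) applies. It gives $d\ge2^c\ge e^2$, whence $d-e+1\ge(1-1/e)d$. Therefore
\[
\reg(X)\le\Bigl(1+\frac{2ec}{e^2-1}\Bigr)\frac{e}{e-1}\,(d-e+1).\qedhere
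\]
\end{proof}

Castelnuovo's inequality controls the term $V=X$ in the definition of $\nu(X)$. What is missing for arbitrary Picard number is a similar inequality on proper subvarieties.

\medskip
\noindent{\bf Question.} Is there an absolute constant $C$ such that $\nu(X)\le Cd$ for every smooth non-degenerate $X$ with $e\ge n-1$?

\end{document}
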